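\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{setspace}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newtheorem{conj}[prop]{Conjecture}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}

\title[Limits of isoperimetric surfaces via area comparison]{A short proof of Schoen's conjecture for limits of isoperimetric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\onehalfspacing

\begin{abstract}
M.~Eichmair and T.~Koerber have shown that an asymptotically flat manifold of dimension $3<n\leq 7$, rate $\tau>n-3$, and nonnegative scalar curvature is Euclidean if a sequence of its isoperimetric surfaces converges to a noncompact area-minimizing boundary. We give a short proof of this theorem that applies to every rate $\tau>(n-2)/2$. Adapting M.~Gromov's proof of the isoperimetric inequality, we show that positive mass alone forces large isoperimetric regions to contain large centered coordinate balls, in every dimension $n\geq 3$.
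\end{abstract}

\maketitle

\section{Introduction}

All Riemannian manifolds in this paper are connected and complete.

The minimal surface proof of the positive mass theorem \cite{SchoenYau} led R.~Schoen to the following conjecture, which is now a theorem of O.~Chodosh and M.~Eichmair \cite[Theorem 1.6]{CCE}.

\begin{conj}\label{conjecture}
Flat $\R^3$ is the only asymptotically flat Riemannian $3$-manifold with nonnegative scalar curvature that contains a noncompact area-minimizing boundary.
\end{conj}

Our terminology agrees with that of \cite{EK} and is set out in Appendix \ref{af appendix} and Appendix \ref{iso appendix}. In particular, asymptotically flat manifolds may have an outermost minimal boundary.

M.~Eichmair and T.~Koerber \cite{EK} have found counterexamples to the analog of Conjecture \ref{conjecture} in dimensions $3<n\leq 7$. Their main result \cite[Theorem 2]{EK} is that, if $\tau>n-3$, this analog does hold for boundaries that are limits of isoperimetric surfaces. Our purpose is to give a short proof of their result, in the following more general form.

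\begin{thm}\label{main theorem}
Let $3\leq n\leq 7$ and $\tau>(n-2)/2$. Let $(M,g)$ be $n$-dimensional, asymptotically flat of rate $\tau$, and of nonnegative scalar curvature. If a sequence of isoperimetric regions $\Omega_1,\,\Omega_2,\ldots\subset M$ converges locally smoothly to a region $\Omega$ whose boundary is noncompact and area-minimizing, then $(M,g)$ is isometric to flat $\R^n$.
\end{thm}

By the positive mass theorem, only the case of positive mass needs to be considered. We exclude this case by locating the large isoperimetric regions. No condition on the sign of the scalar curvature and no upper bound on the dimension are needed for this step. Below, $\omega_n$ is the volume of the Euclidean unit ball and $B_r\subset M$ is the compact region enclosed by the coordinate sphere $S_r=\{|x|=r\}$.

\begin{thm}\label{centering}
Let $n\geq 3$ and $\tau>(n-2)/2$. Let $(M,g)$ be $n$-dimensional, asymptotically flat of rate $\tau$, and of mass $m>0$. Let $\Omega_1,\,\Omega_2,\ldots\subset M$ be isoperimetric regions with $|\Omega_k|=\omega_n\,\lambda_k^n$ and $\lambda_k\to\infty$. Then
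\begin{equation}\label{L1 centering}
|\Omega_k\,\triangle\, B_{\lambda_k}|=o(\lambda_k^n).
\end{equation}
Moreover, given $\theta\in(0,1)$, we have $B_{\theta\,\lambda_k}\subset\Omega_k$ for all large $k$.
\end{thm}

\begin{rema}
Since $n-3\geq (n-2)/2$ when $n>3$, Theorem \ref{main theorem} contains \cite[Theorem 2]{EK}. It also settles the range $(n-2)/2<\tau\leq n-3$, which is left open in \cite[Remark 4]{EK}. According to \cite[Corollary 3]{EK}, a large isoperimetric region either contains or avoids a given compact set. Theorem \ref{centering} shows that the first alternative always holds.
\end{rema}

\subsection*{Outline of the argument}
The proof in \cite{EK} is a study of the limit surface. It establishes an asymptotic expansion of this surface and a strong form of stability, applies the positive mass theorem in dimension $n-1$ to it, produces a surface of the same kind through every point by perturbing the metric, and concludes with Liouville theorems. None of these steps is needed here. We compare the area of $\partial\Omega_k$ with that of a coordinate sphere instead.

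The main estimate is Proposition \ref{lower bound}: if $m\geq0$, every compact region $\Omega$ of large volume $\omega_n\,\lambda^n$ satisfies
\begin{equation}\label{intro estimate}
|\partial\Omega|\geq n\,\omega_n\,\lambda^{n-1}-\frac{(n-1)\,m}{\lambda}\int_{\Omega\setminus B_1}|x|^{2-n}\,\dd x-o(\lambda).
\end{equation}
Centered coordinate balls give equality up to $o(\lambda)$; see Lemma \ref{balls}. Among sets of given Euclidean volume, they are also the only maximizers of the integral of $|x|^{2-n}$. If $m>0$, isoperimetric regions must almost maximize this integral, and \eqref{L1 centering} follows. A standard density estimate then gives the rest of Theorem \ref{centering}.

To prove \eqref{intro estimate}, we use that the transport proof of the Euclidean isoperimetric inequality also yields
\begin{equation}\label{intro serre}
n\,\omega_n^{\frac1n}\left(\int_E(\det A^{\sym})^{\frac{1}{n-1}}\,\dd x\right)^{\frac{n-1}{n}}\leq\int_{\partial E}|A\,\bar\nu|\,\dd\bar\mu+\int_E|\dv A|\,\dd x
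\end{equation}
for matrix fields $A$ whose symmetric part $A^{\sym}$ is positive definite; see Lemma \ref{serre}. For $A=\sqrt{\det g}\;g^{-1/2}$, the first two integrals are exactly the volume of $E$ and the area of $\partial E$ with respect to $g$. The third integral is too large, and we make two corrections to reduce it. To first order, $\dv A$ is a multiple of the vector field whose flux defines the mass. Multiplying $A$ by a field of rotations removes the divergence-free part of this vector field and leaves $|A\,\bar\nu|$ unchanged. As the scalar curvature is integrable, what remains is essentially $-(n-1)\,m\,|x|^{-n}\,x$. We cancel this term by contracting $A$ slightly in the directions tangent to the coordinate spheres. The resulting loss of determinant is the integral in \eqref{intro estimate}.

Besides basic facts on sets of finite perimeter and the monotonicity formula, we rely on two results: the existence of the Brenier map, Theorem \ref{brenier}, and the positive mass theorem in dimension $n$, Theorem \ref{pmt}. The latter serves only to reduce to the case $m>0$, a reduction that is also made in \cite{EK}.

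\subsection*{Outline of related results}
Locating isoperimetric regions by showing that off-center competitors have too much area is the strategy of M.~Eichmair and J.~Metzger \cite{EM1,EM2}, who build on H.~Bray's comparison argument for the Schwarzschild metric \cite{Bray}. Their work includes Theorem \ref{centering} for metrics that are asymptotic to Schwarzschild. In dimension $3$, large isoperimetric regions are known to be centered, and even unique, under general asymptotics. This is due to O.~Chodosh, M.~Eichmair, Y.~Shi, and H.~Yu \cite{CESY} if the scalar curvature is nonnegative, and to H.~Yu \cite{Yu} if it decays sufficiently fast. The argument in \cite[\S4]{Yu} is the closest to ours. It derives centering from a sharp isoperimetric inequality with a mass term, applied to a conformal metric of smaller mass. H.~Yu points out that the same would work in higher dimensions if such an inequality and such a metric were available there. Other higher-dimensional versions of Conjecture \ref{conjecture} have been studied by S.~He, Y.~Shi, and H.~Yu \cite{HSY}.

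For symmetric $A$, inequality \eqref{intro serre} is due to D.~Serre \cite{Serre}. Its proof is M.~Gromov's \cite{Gromov}, run with the Brenier map as in \cite{FMP}, and carries over to nonsymmetric $A$. Rotating an orthonormal frame so that its divergence becomes a gradient is reminiscent of J.~Nester's gauge condition \cite{Nester}. We have not found the construction in Proposition \ref{matrix field} or estimate \eqref{intro estimate} in the literature.

\section{A matrix field with small divergence}\label{matrix section}

In this section, $(M,g)$ has dimension $n\geq3$ and is asymptotically flat of rate $\tau$ with mass $m\geq0$. Since we are free to decrease $\tau$, we assume that
\begin{equation}\label{tau}
n-2<2\,\tau<n-1.
\end{equation}
In particular, $\tau<n-2$.

We work in the chart at infinity and regard $g$ as a field of symmetric matrices. The derivative $D$, the trace $\tr$, the divergence $\dv$, and the products and norms of vectors are Euclidean. The divergence of a matrix field is given by $(\dv A)_i=\sum_j\partial_jA_{ij}$. We write $C$ for constants that depend only on $(M,g)$, the chart, and the exponents involved.

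Let $0<\alpha<n$, $y\in\R^n$, and $\lambda>0$. Every measurable set $E\subset M\setminus B_1$ with $|E|\leq\omega_n\,\lambda^n$ satisfies
\begin{equation}\label{rearrangement}
\int_E|x-y|^{-\alpha}\,\dd x\leq\int_{B^n_\lambda(y)}|x-y|^{-\alpha}\,\dd x+\lambda^{-\alpha}\,|E|_{\bar g}\leq C\,\lambda^{n-\alpha}.
\end{equation}

The section is devoted to the following construction.

\begin{prop}\label{matrix field}
There are $r_0>1$ and a matrix field $A$ of class $C^1$ on $\{|x|>1\}$ such that, on $\{|x|\geq r_0\}$, $A^{\sym}$ is positive definite,
\begin{align}
|A\,\xi|&\leq\sqrt{\det g}\;|g^{-1/2}\,\xi|\qquad\text{for all }\xi\in\R^n,\text{ and}\label{A area}\\
(\det A^{\sym})^{\frac1{n-1}}&=\sqrt{\det g}-m\,|x|^{2-n}+O(|x|^{-2\,\tau}).\label{A volume}
\end{align}
Moreover, as $\lambda\to\infty$, uniformly for all measurable $E\subset M\setminus B_{r_0}$ with $|E|\leq\omega_n\,\lambda^n$,
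\begin{equation}\label{A divergence}
\int_E|\dv A|\,\dd x=o(\lambda).
\end{equation}
\end{prop}

Let $\sigma$ be a smooth field of symmetric matrices on $\R^n$ with $\sigma=g-I$ on $\{|x|\geq1\}$ and let
\[
Y=\tfrac12\,(\dv\sigma-D\tr\sigma).
\]
Then $|Y|+|x|\,|DY|\leq C\,|x|^{-1-\tau}$ on $\R^n\setminus\{0\}$. The scalar curvature of $g$ equals $2\dv Y+O(|x|^{-2-2\,\tau})$. Since it is integrable and $2+2\,\tau>n$, we have $\dv Y\in L^1(\R^n)$. By the definition \eqref{mass} of the mass,
\begin{equation}\label{flux}
\int_{\R^n}\dv Y\,\dd x=\lim_{r\to\infty}\int_{S_r}Y\cdot\bar\nu\,\dd\bar\mu=(n-1)\,n\,\omega_n\,m.
\end{equation}
Let $K(x)=(n\,\omega_n)^{-1}\,|x|^{-n}\,x$. The next lemma is the Helmholtz decomposition of $Y$.

\begin{lem}\label{helmholtz}
There is a field $W$ of antisymmetric matrices of class $C^1$ on $\R^n$ with
\[
|W|+|x|\,|DW|=O(|x|^{-\tau})\qquad\text{and}\qquad\dv W=Y-K*\dv Y.
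\]
\end{lem}
\begin{proof}
Let $W_{ij}=K_j*Y_i-K_i*Y_j$. By the decay of $Y$ and $DY$, these convolutions converge absolutely and are of class $C^1$, with $\partial_\ell(K_j*Y_i)=K_j*\partial_\ell Y_i$. If $1<\alpha<n$ and $x\neq0$, the integral
\[
\int_{\R^n}|x-y|^{1-n}\,|y|^{-\alpha}\,\dd y
\]
is finite and, by scaling, a constant multiple of $|x|^{1-\alpha}$. The choices $\alpha=1+\tau$ and $\alpha=2+\tau$ give the estimates for $W$ and $DW$. In polar coordinates,
\[
\sum_{j=1}^n(K_j*\partial_jY_i)(x)=-\frac1{n\,\omega_n}\int_{\{|z|=1\}}\int_0^\infty\frac{d}{dt}\,Y_i(x-t\,z)\,\dd t\,\dd\bar\mu(z)=Y_i(x).
\]
Hence, $\sum_j\partial_jW_{ij}=Y_i-K_i*\dv Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{matrix field}]
Let
\[
T=m\,|x|^{2-n}\,\big(I-|x|^{-2}\,x\otimes x\big).
\]
Since $\dv(|x|^{2-n}\,I)=(2-n)\,|x|^{-n}\,x$ and $\dv(|x|^{-n}\,x\otimes x)=|x|^{-n}\,x$, we have
\begin{equation}\label{T}
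\tr T=(n-1)\,m\,|x|^{2-n}\qquad\text{and}\qquad\dv T=-(n-1)\,n\,\omega_n\,m\,K.
\end{equation}
With $W$ as in Lemma \ref{helmholtz}, we define
\[
A=\sqrt{\det g}\;\exp(W)\,(I-T)\,g^{-1/2}.
\]
As $|x|\to\infty$, we have $T\to0$ and $A\to I$. Using that $m\geq0$, we may choose $r_0>1$ such that $0\leq T\leq I$ and $A^{\sym}\geq\frac12\,I$ on $\{|x|\geq r_0\}$. There, $I-T$ does not increase length. Since $\exp(W)$ is orthogonal, \eqref{A area} follows.

The fields $\sigma$, $W$, and $T$ are $O(|x|^{-\tau})$ and their first derivatives are $O(|x|^{-1-\tau})$. As $A$ is a smooth function of $(\sigma,W,T)$, Taylor's theorem gives
\begin{equation}\label{A expansion}
A=I+\tfrac12\,\big((\tr\sigma)\,I-\sigma\big)+W-T+Q\qquad\text{where}\qquad|Q|+|x|\,|DQ|=O(|x|^{-2\,\tau}).
\end{equation}
By \eqref{T} and \eqref{A expansion},
\[
\det A^{\sym}=1+\tr(A-I)+O(|x|^{-2\,\tau})=1+(n-1)\,\big(\tfrac12\tr\sigma-m\,|x|^{2-n}\big)+O(|x|^{-2\,\tau}).
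\]
This proves \eqref{A volume}, because $\sqrt{\det g}=1+\frac12\tr\sigma+O(|x|^{-2\,\tau})$.

The divergence of the second term in \eqref{A expansion} is $-Y$. Using Lemma \ref{helmholtz}, \eqref{T}, and \eqref{flux}, we find
\begin{equation}\label{div A}
\begin{aligned}
(\dv A)(x)&=-(K*\dv Y)(x)+(n-1)\,n\,\omega_n\,m\,K(x)+O(|x|^{-1-2\,\tau})\\
&=\int_{\R^n}\big(K(x)-K(x-y)\big)\,(\dv Y)(y)\,\dd y+O(|x|^{-1-2\,\tau}).
\end{aligned}
\end{equation}
For both $\beta=0$ and $\beta=1/2$, we have
\[
|K(x)-K(x-y)|\leq C\,|y|^\beta\,\big(|x|^{1-n-\beta}+|x-y|^{1-n-\beta}\big).
\]
Indeed, if $|x|\geq2\,|y|$, the left side is at most $C\,|y|\,|x|^{-n}$. Otherwise, $|x|$ and $|x-y|$ are at most $3\,|y|$ and the triangle inequality suffices. We now integrate \eqref{div A} over $E$. By Fubini's theorem and \eqref{rearrangement}, using that $1+2\,\tau<n$,
\[
\lambda^{-1}\int_E|\dv A|\,\dd x\leq C\int_{\R^n}\min\big\{1,\lambda^{-1/2}\,|y|^{1/2}\big\}\,|(\dv Y)(y)|\,\dd y+C\,\lambda^{n-2-2\,\tau}.
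\]
The right side does not depend on $E$. It tends to zero by dominated convergence and \eqref{tau}.
\end{proof}

\section{Area estimates for large regions}

In this section, we keep the assumptions and the notation of Section \ref{matrix section}. We prove \eqref{intro estimate} and check that it is sharp for centered coordinate balls.

\begin{prop}\label{lower bound}
As $\lambda\to\infty$, uniformly for all bounded sets $\Omega\subset M$ of finite perimeter with $|\Omega|=\omega_n\,\lambda^n$,
\[
|\partial^*\Omega|\geq n\,\omega_n\,\lambda^{n-1}-\frac{(n-1)\,m}{\lambda}\int_{\Omega\setminus B_1}|x|^{2-n}\,\dd x-o(\lambda).
\]
\end{prop}
\begin{proof}
Let $r_0$ and $A$ be as in Proposition \ref{matrix field} and let $E=\Omega\setminus B_{r_0}$. The area elements of $\partial^*E$ with respect to $g$ and $\bar g$ are related by $\dd\mu=\sqrt{\det g}\;|g^{-1/2}\,\bar\nu|\,\dd\bar\mu$. Thus, by \eqref{A area},
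\[
\int_{\partial^*E}|A\,\bar\nu|\,\dd\bar\mu\leq|\partial^*E|\leq|\partial^*\Omega|+|S_{r_0}|.
\]
Let $L=\int_{\Omega\setminus B_1}|x|^{2-n}\,\dd x$. By \eqref{rearrangement} and \eqref{tau}, we have $L=O(\lambda^2)$ and $\int_E|x|^{-2\,\tau}\,\dd x=o(\lambda^2)$. Integrating \eqref{A volume} and noting that $B_{r_0}$ contributes $O(1)$ to $|\Omega|$ and to $L$, we obtain
\[
\int_E(\det A^{\sym})^{\frac1{n-1}}\,\dd x=\omega_n\,\lambda^n-m\,L+o(\lambda^2).
\]
Lemma \ref{serre} and \eqref{A divergence} now give
\[
|\partial^*\Omega|+o(\lambda)\geq n\,\omega_n^{\frac1n}\,\big(\omega_n\,\lambda^n-m\,L+o(\lambda^2)\big)^{\frac{n-1}n}=n\,\omega_n\,\lambda^{n-1}-\frac{(n-1)\,m}{\lambda}\,L+o(\lambda).\qedhere
\]
\end{proof}

For $n=3$, the following expansion is an observation of X.-Q.~Fan, P.~Miao, Y.~Shi, and L.-F.~Tam; see \cite{FST}.

\begin{lem}\label{balls}
Let $\lambda=\lambda(r)$ be defined by $|B_r|=\omega_n\,\lambda^n$. As $r\to\infty$,
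\[
|S_r|=n\,\omega_n\,\lambda^{n-1}-\frac{(n-1)\,m}{\lambda}\int_{B^n_\lambda(0)}|x|^{2-n}\,\dd x+o(\lambda).
\]
\end{lem}
\begin{proof}
Let $J=\frac12\int_{B^n_r(0)}\tr\sigma\,\dd x$ and note that $J=O(r^{n-\tau})$. By \eqref{tau}, $|B_r|=\omega_n\,r^n+J+o(r^2)$. Consequently, $\lambda=r+o(r)$ and, using \eqref{tau} again,
\begin{equation}\label{lambda vs r}
n\,\omega_n\,\lambda^{n-1}=n\,\omega_n\,r^{n-1}+(n-1)\,r^{-1}\,J+o(r).
\end{equation}
Let $X=\frac12\,((\tr\sigma)\,x-\sigma\,x)$. On $S_r$, we have $\dd\mu=(1+r^{-1}\,X\cdot\bar\nu+O(r^{-2\,\tau}))\,\dd\bar\mu$. Since $\dv X=\frac{n-1}2\tr\sigma-x\cdot Y$, the divergence theorem and \eqref{lambda vs r} show that
\[
|S_r|=n\,\omega_n\,r^{n-1}+r^{-1}\int_{B^n_r(0)}\dv X\,\dd x+o(r)=n\,\omega_n\,\lambda^{n-1}-r^{-1}\int_{B^n_r(0)}x\cdot Y\,\dd x+o(r).
\]
By \eqref{flux},
\[
\int_{B^n_r(0)}x\cdot Y\,\dd x=\int_0^rs\int_{\{|x|=s\}}Y\cdot\bar\nu\,\dd\bar\mu\,\dd s=\tfrac12\,(n-1)\,n\,\omega_n\,m\,r^2+o(r^2).
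\]
It remains to note that $\int_{B^n_\lambda(0)}|x|^{2-n}\,\dd x=\frac12\,n\,\omega_n\,\lambda^2$.
\end{proof}

\section{Proof of Theorem \ref{main theorem}}

In this section, we first prove Theorem \ref{centering} and then deduce Theorem \ref{main theorem} from it.

\begin{proof}[Proof of Theorem \ref{centering}]
We may assume \eqref{tau}. Let $E_k=\lambda_k^{-1}\,(\Omega_k\setminus B_1)\subset\R^n$. By \eqref{rearrangement} with $\alpha=\tau$, we have $|E_k|_{\bar g}=\omega_n+o(1)$.

The area of $\partial\Omega_k$ is at most that of the coordinate sphere $S_r$ with $|B_r|=|\Omega_k|$. We insert Proposition \ref{lower bound} and Lemma \ref{balls} into this inequality and divide by $(n-1)\,m\,\lambda_k>0$. This gives
\[
\int_{E_k}|x|^{2-n}\,\dd x\geq\int_{B^n_1(0)}|x|^{2-n}\,\dd x-o(1).
\]
The function $|x|^{2-n}-1$ is positive inside the unit sphere and negative outside of it. Hence,
\[
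\int_{E_k\triangle B^n_1(0)}\big||x|^{2-n}-1\big|\,\dd x=\int_{B^n_1(0)}\big(|x|^{2-n}-1\big)\,\dd x-\int_{E_k}\big(|x|^{2-n}-1\big)\,\dd x\leq o(1).
\]
Outside of any neighborhood of the unit sphere, the integrand on the left has a positive lower bound. It follows that $|E_k\,\triangle\,B^n_1(0)|_{\bar g}=o(1)$, which proves \eqref{L1 centering}.

Now, let $0<\theta<\theta'<1$ and $v_k(r)=|B_r\setminus\Omega_k|$. Let $k$ be large, so that, in particular, $|B_{\theta'\lambda_k}|<|\Omega_k|$. The function $v_k$ is nondecreasing and locally Lipschitz. By Lemma \ref{crude}, Lemma \ref{outward}, and the coarea formula,
\[
\gamma\,v_k(r)^{\frac{n-1}n}\leq|\partial^*(B_r\setminus\Omega_k)|\leq2\,|S_r\setminus\Omega_k|\leq4\,v_k'(r)
\]
for almost every $r\in(\theta\,\lambda_k,\theta'\,\lambda_k)$. If $v_k(\theta\,\lambda_k)>0$, integration yields
\[
v_k(\theta'\,\lambda_k)^{\frac1n}\geq\frac{\gamma\,(\theta'-\theta)}{4\,n}\,\lambda_k.
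\]
By \eqref{L1 centering}, this can happen for only finitely many $k$. For all other $k$, the set $B_{\theta\,\lambda_k}\setminus\Omega_k$ has volume zero. As $\Omega_k$ is closed, this set is empty.
\end{proof}

\begin{rema}
If $n\geq8$, solutions of the isoperimetric problem may have singular boundary. The only property of $\Omega_k$ used above, apart from being closed, is \eqref{comparison}. Theorem \ref{centering} therefore holds, up to null sets, for all bounded minimizers in the class of sets of finite perimeter.
\end{rema}

\begin{proof}[Proof of Theorem \ref{main theorem}]
We first check that $|\Omega_k|\to\infty$. The hypersurface $\partial\Omega$ is unbounded, properly embedded, and minimal. Since the end of $(M,g)$ has bounded geometry, the monotonicity formula shows that $\partial\Omega$ has a definite amount of area in each of infinitely many disjoint unit balls. Thus $|\partial\Omega|=\infty$ and hence $|\partial\Omega_k|\to\infty$. Comparison with a coordinate ball of the same volume in $M\setminus B_1$ gives
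\[
|\partial\Omega_k|\leq|\partial M|+C\,|\Omega_k|^{\frac{n-1}n},
\]
so that indeed $|\Omega_k|\to\infty$.

Assume that $(M,g)$ is not isometric to flat $\R^n$. Then $m>0$ by Theorem \ref{pmt}. By Theorem \ref{centering}, every compact subset of $M$ lies in $\Omega_k$ for all large $k$. Therefore, $\Omega=M$ and $\partial\Omega=\emptyset$. This contradicts the assumption that $\partial\Omega$ is noncompact.
\end{proof}

\appendix

\section{Asymptotically flat manifolds}\label{af appendix}

In this appendix, we fix our conventions and state the positive mass theorem.

We write $\bar g$ for the Euclidean metric, $B^n_r(y)$ for Euclidean balls, $\dd x$ for Lebesgue measure, and $\bar\nu$ and $\dd\bar\mu$ for the Euclidean outward unit normal and area element. The volume of a set and the area of a hypersurface are denoted by $|\cdot|$ when taken with respect to $g$ and by $|\cdot|_{\bar g}$ when taken with respect to $\bar g$.

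A Riemannian manifold $(M,g)$ of dimension $n\geq3$ is called asymptotically flat of rate $\tau>(n-2)/2$ if its scalar curvature is integrable and if the complement of a compact set is identified with $\{x\in\R^n:|x|>1/2\}$ by a chart, the chart at infinity, in which
\[
|g-\bar g|+|x|\,|Dg|+|x|^2\,|D^2g|=O(|x|^{-\tau}).
\]
A nonempty boundary $\partial M$ is required to be minimal and to contain every closed minimal hypersurface of $(M,g)$. For $r>1/2$, we let $S_r=\{|x|=r\}$ and $B_r=M\setminus\{|x|>r\}$. The mass \cite{ADM,Bartnik} of $(M,g)$ is
\begin{equation}\label{mass}
m=\frac1{2\,(n-1)\,n\,\omega_n}\,\lim_{r\to\infty}\int_{S_r}\sum_{i,\,j=1}^n(\partial_jg_{ij}-\partial_ig_{jj})\,\bar\nu^i\,\dd\bar\mu.
\end{equation}

\begin{thm}[R.~Schoen and S.-T.~Yau {\cite{SchoenYau,Schoen}}]\label{pmt}
An asymptotically flat Riemannian manifold of dimension $3\leq n\leq7$ with nonnegative scalar curvature either has positive mass or is isometric to flat $\R^n$.
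\end{thm}

See \cite[Theorem 1.5]{LLU} for a statement under the present decay assumptions and, e.g., \cite{HirschMiao} for the case where $\partial M\neq\emptyset$. The conditions on $\partial M$ enter our argument only through Theorem \ref{pmt}.

\section{Isoperimetric regions}\label{iso appendix}

In this appendix, $(M,g)$ is asymptotically flat of dimension $n\geq3$. We give the relevant definitions and prove two standard lemmas. For sets of finite perimeter, we refer to \cite{Maggi}.

Attach an open collar to $\partial M$ to obtain a manifold $\hat M$ without boundary. A region is a set $\Omega\subset M$ for which $\Omega\cup(\hat M\setminus M)$ is a properly embedded $n$-dimensional submanifold of $\hat M$. The boundary of this submanifold is denoted by $\partial\Omega$. We call $\partial\Omega$ area-minimizing if no modification of $\Omega$ within a compact set decreases area. A compact region is isoperimetric if its boundary has least area among all compact regions of the same volume.

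Given a set $F\subset M$ of finite perimeter, $\partial^*F$ denotes its reduced boundary in the interior of $M$. If $\Omega$ is an isoperimetric region, then
\begin{equation}\label{comparison}
|\partial^*\Omega|\leq|\partial^*F|\qquad\text{for all bounded }F\supset B_1\text{ of finite perimeter with }|F|=|\Omega|.
\end{equation}
To see this, note that $|\partial^*\Omega|\leq|\partial\Omega|$, approximate $F$ in volume and perimeter by compact regions containing $B_{3/4}$, and restore the volume by adding or removing a small ball.

\begin{lem}\label{crude}
There is $\gamma>0$ such that $\gamma\,|F|^{\frac{n-1}n}\leq|\partial^*F|$ for every bounded set $F\subset M$ of finite perimeter.
\end{lem}
\begin{proof}
Let $a=|\partial^*F|^{n/(n-1)}$. The divergence theorem for $x/|x|$ on $F\setminus B_1$ shows that the Euclidean perimeter of this set is at most $2\,|\partial^*F\setminus B_1|_{\bar g}$. By the Euclidean isoperimetric inequality, $|F\setminus B_1|\leq C\,a$. By the relative isoperimetric inequality in the compact connected manifold $B_2$, either $|B_2\cap F|\leq C\,a$ or $|B_2\setminus F|\leq C\,a$. In the second case, $|B_2\setminus B_1|\leq|B_2\setminus F|+|F\setminus B_1|\leq C\,a$. Then $a$ is bounded below by a positive constant, so that $|B_2\cap F|\leq C\,a$ in this case as well.
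\end{proof}

\begin{lem}\label{outward}
There is $r_1>1$ such that, for every isoperimetric region $\Omega$ and almost every $r>r_1$ with $|B_r|<|\Omega|$,
\[
|\partial^*(B_r\setminus\Omega)|\leq2\,|S_r\setminus\Omega|.
\]
\end{lem}
\begin{proof}
Let $N$ be the outward unit normal field of the spheres $S_r$ with respect to $g$. Since $\dv_gN=(n-1+o(1))\,|x|^{-1}$, there is $r_1>1$ such that $\dv_gN>0$ on $M\setminus B_{r_1}$. Let $F=\Omega\cup B_r$. For almost every $\rho>r_1$, the divergence theorem for $N$ on $F\setminus B_\rho$ gives $|F\cap S_\rho|\leq|\partial^*F\setminus B_\rho|$, that is,
\[
|\partial^*(F\cap B_\rho)|\leq|\partial^*F|.
\]
By lower semicontinuity of the perimeter, this holds for every $\rho>r_1$. Since $|B_r|<|\Omega|\leq|F|$ and $F$ is bounded, we may choose $\rho>r$ with $|F\cap B_\rho|=|\Omega|$. By \eqref{comparison}, for almost every $r$,
\[
|\partial^*\Omega|\leq|\partial^*F|=|\partial^*\Omega\setminus B_r|+|S_r\setminus\Omega|.
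\]
Consequently, $|\partial^*(B_r\setminus\Omega)|=|B_r\cap\partial^*\Omega|+|S_r\setminus\Omega|\leq2\,|S_r\setminus\Omega|$.
\end{proof}

\section{An isoperimetric inequality for matrix fields}

In this appendix, we prove \eqref{intro serre}, following \cite{Gromov,Serre}. For a convex function $\varphi$, we write $D^2\varphi$ for the density of the absolutely continuous part of its distributional Hessian.

\begin{thm}[Y.~Brenier {\cite{Brenier}} and R.~McCann {\cite{McCann95}, \cite[\S4]{McCann97}}]\label{brenier}
Let $E\subset\R^n$ be bounded and measurable and let $f:E\to(0,\infty)$ satisfy $\int_Ef\,\dd x=\omega_n$. There is a convex function $\varphi:\R^n\to\R$ with $|D\varphi|\leq1$ whose gradient pushes $f\,\dd x$ forward to Lebesgue measure on $B^n_1(0)$. It satisfies $\det D^2\varphi=f$ almost everywhere in $E$.
\end{thm}

\begin{lem}\label{serre}
Let $E\subset\R^n$ be a bounded set of finite perimeter and positive volume. Let $A$ be a matrix field of class $C^1$ near the closure of $E$ such that $A^{\sym}=\frac12\,(A+A^\top)$ is positive definite on $E$. Then
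\[
n\,\omega_n^{\frac1n}\left(\int_E(\det A^{\sym})^{\frac1{n-1}}\,\dd x\right)^{\frac{n-1}n}\leq\int_{\partial^*E}|A\,\bar\nu|\,\dd\bar\mu+\int_E|\dv A|\,\dd x.
\]
\end{lem}
\begin{proof}
Let $w=(\det A^{\sym})^{1/(n-1)}$ and define $s>0$ by $\int_Ew\,\dd x=\omega_n\,s^n$. The left side of the asserted inequality equals $n\,\omega_n\,s^{n-1}$. Let $\varphi$ be given by Theorem \ref{brenier} with $f=s^{-n}\,w$. By the inequality of arithmetic and geometric means, almost everywhere in $E$,
\begin{equation}\label{amgm}
\tr(A^{\sym}\,D^2\varphi)\geq n\,(\det A^{\sym}\,\det D^2\varphi)^{\frac1n}=n\,s^{-1}\,w.
\end{equation}
The mollifications $\varphi_\varepsilon$ of $\varphi$ are smooth and convex with $|D\varphi_\varepsilon|\leq1$. By the Lebesgue differentiation theorem for measures, $D^2\varphi_\varepsilon\to D^2\varphi$ almost everywhere as $\varepsilon\to0$. We apply the divergence theorem to $A^\top D\varphi_\varepsilon$. As $D^2\varphi_\varepsilon$ is symmetric,
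\begin{align*}
\int_E\tr(A^{\sym}\,D^2\varphi_\varepsilon)\,\dd x&=\int_{\partial^*E}D\varphi_\varepsilon\cdot A\,\bar\nu\,\dd\bar\mu-\int_ED\varphi_\varepsilon\cdot\dv A\,\dd x\\
&\leq\int_{\partial^*E}|A\,\bar\nu|\,\dd\bar\mu+\int_E|\dv A|\,\dd x.
\end{align*}
The integrand on the left is nonnegative. By Fatou's lemma and \eqref{amgm}, the lower limit of its integral is at least $n\,s^{-1}\int_Ew\,\dd x=n\,\omega_n\,s^{n-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} R.~Arnowitt, S.~Deser, and C.~Misner, Coordinate invariance and energy expressions in general relativity, \emph{Phys. Rev.} 122 (1961), 997--1006.

\bibitem{Bartnik} R.~Bartnik, The mass of an asymptotically flat manifold, \emph{Comm. Pure Appl. Math.} 39 (1986), 661--693.

\bibitem{Bray} H.~Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, Ph.D. thesis, Stanford University, 1997.

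\bibitem{Brenier} Y.~Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991), 375--417.

\bibitem{CCE} A.~Carlotto, O.~Chodosh, and M.~Eichmair, Effective versions of the positive mass theorem, \emph{Invent. Math.} 206 (2016), 975--1016.

\bibitem{CESY} O.~Chodosh, M.~Eichmair, Y.~Shi, and H.~Yu, Isoperimetry, scalar curvature, and mass in asymptotically flat Riemannian $3$-manifolds, \emph{Comm. Pure Appl. Math.} 74 (2021), 865--905.

\bibitem{EK} M.~Eichmair and T.~Koerber, Schoen's conjecture for limits of isoperimetric surfaces, arXiv:2303.12200.

\bibitem{EM1} M.~Eichmair and J.~Metzger, Large isoperimetric surfaces in initial data sets, \emph{J. Differential Geom.} 94 (2013), 159--186.

\bibitem{EM2} M.~Eichmair and J.~Metzger, Unique isoperimetric foliations of asymptotically flat manifolds in all dimensions, \emph{Invent. Math.} 194 (2013), 591--630.

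\bibitem{FST} X.-Q.~Fan, Y.~Shi, and L.-F.~Tam, Large-sphere and small-sphere limits of the Brown--York mass, \emph{Comm. Anal. Geom.} 17 (2009), 37--72.

\bibitem{FMP} A.~Figalli, F.~Maggi, and A.~Pratelli, A mass transportation approach to quantitative isoperimetric inequalities, \emph{Invent. Math.} 182 (2010), 167--211.

\bibitem{Gromov} M.~Gromov, Isoperimetric inequalities in Riemannian manifolds, appendix to V.~Milman and G.~Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{HSY} S.~He, Y.~Shi, and H.~Yu, Foliation of area minimizing hypersurfaces in asymptotically flat manifolds and Schoen's conjecture, arXiv:2406.16242.

\bibitem{HirschMiao} S.~Hirsch and P.~Miao, A positive mass theorem for manifolds with boundary, \emph{Pacific J. Math.} 306 (2020), 185--201.

\bibitem{LLU} D.~Lee, M.~Lesourd, and R.~Unger, Density and positive mass theorems for incomplete manifolds, \emph{Calc. Var. Partial Differential Equations} 62 (2023); numbering as in arXiv:2201.01328.

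\bibitem{Maggi} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge Stud. Adv. Math. 135, Cambridge University Press, 2012.

\bibitem{McCann95} R.~McCann, Existence and uniqueness of monotone measure-preserving maps, \emph{Duke Math. J.} 80 (1995), 309--323.

\bibitem{McCann97} R.~McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997), 153--179.

\bibitem{Nester} J.~Nester, A gauge condition for orthonormal three-frames, \emph{J. Math. Phys.} 30 (1989), 624--626.

\bibitem{Schoen} R.~Schoen, Variational theory for the total scalar curvature functional for Riemannian metrics and related topics, in \emph{Topics in calculus of variations}, Lecture Notes in Math. 1365, Springer, 1989, 120--154.

\bibitem{SchoenYau} R.~Schoen and S.-T.~Yau, On the proof of the positive mass conjecture in general relativity, \emph{Comm. Math. Phys.} 65 (1979), 45--76.

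\bibitem{Serre} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 35 (2018), 1209--1234.

\bibitem{Yu} H.~Yu, Isoperimetry for asymptotically flat $3$-manifolds with positive ADM mass, arXiv:2008.13307.

\end{thebibliography}

\end{document}
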